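\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Exceptional sets for absolute continuity]{A sharp exceptional set estimate for absolute continuity in analytic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $\mu_{t}$ be the stationary measures of a non-degenerate real analytic family of iterated function systems on the line, affine or not. I prove that if the entropy exceeds the Lyapunov exponent, then $\mu_{t}$ has a density in $L^{q}$ for some $q > 1$, unless $t$ belongs to a set of Hausdorff dimension zero. The exceptional set can be residual.

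Earlier results of this kind needed transversality, or affine maps and a convolution structure. Here, $\mu_{t}$ is viewed locally in $t$ as a family of projections of a planar measure, and the projections are treated by an estimate resembling one which Orponen used for the visibility problem.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a finite set with at least two elements, and let $J \subset \R$ be an open interval. An \emph{analytic family} consists of maps $f_{i,t} \colon [0,1] \to (0,1)$, $i \in \Lambda$, $t \in J$, such that $(t,x) \mapsto f_{i,t}(x)$ is real analytic near $J \times [0,1]$, and $0 < |f_{i,t}'| < 1$. For $\omega \in \Lambda^{\N}$, write
\begin{displaymath} x_{t}(\omega) := \lim_{n \to \infty} f_{\omega_{1},t} \circ \cdots \circ f_{\omega_{n},t}(0). \end{displaymath}
The family is \emph{non-degenerate}, if the functions $t \mapsto x_{t}(\omega)$, $\omega \in \Lambda^{\N}$, are pairwise distinct. Fix a positive probability vector $p = (p_{i})_{i \in \Lambda}$, and let $\mu_{t}$ be the law of $x_{t}$ under $\PP := p^{\N}$. The entropy and the Lyapunov exponent are
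\begin{displaymath} h := -\sum_{i} p_{i}\log p_{i} \quad \text{and} \quad \chi(t) := -\sum_{i} p_{i} \int \log |f_{i,t}'| \, d\mu_{t}. \end{displaymath}
Here is what I prove:
\begin{thm}\label{main} For every non-degenerate analytic family and every $p$, there is a set $E \subset J$ with $\dim E = 0$ and the following property. If $t \in J \setminus E$ and $h > \chi(t)$, then $\mu_{t}$ is absolutely continuous, with a density in $L^{q}$ for some $q = q(t) > 1$. In general, $E$ cannot be taken countable, or even meagre.
\end{thm}
This settles, in the uniformly contracting case, the problem of typical absolute continuity in analytic families. The corresponding problem for dimension was solved by Hochman \cite{Ho} for affine maps, by Hochman and Solomyak \cite{HS} for M\"obius maps, and by Rapaport \cite{Ra} in general.

Much less was known about absolute continuity. Under a transversality hypothesis, which typically holds only in a part of the parameter range, it is known for almost every $t$, see \cite{So,SSU,BSSS}; the bounds for $\dim E$ given by that method are positive, see \cite{PS}. Shmerkin \cite{Sh}, and Shmerkin and Solomyak \cite{SS}, obtained $\dim E = 0$ for affine maps with a common contraction ratio, where $\mu_{t}$ is an infinite convolution. K\"aenm\"aki and Orponen \cite{KO} allowed different ratios, provided that only the translations depend on $t$. When different ratios vary, Saglietti, Shmerkin and Solomyak \cite{SSS} proved absolute continuity for Lebesgue almost every vector of ratios. For non-affine maps without transversality, I know of no earlier general result, even for almost every $t$.

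Part (b) below replaces the Lebesgue null set in \cite{SSS} by a set which meets every ray from the origin in dimension zero.
\begin{cor}\label{cor} The following statements hold for all $t$ outside a set of dimension zero.
\begin{itemize}
\item[(a)] In a non-degenerate analytic family, the attractor $x_{t}(\Lambda^{\N})$ has positive length whenever the sums $\sum_{w \in \Lambda^{n}} \|(f_{w_{1},t} \circ \cdots \circ f_{w_{n},t})'\|_{\infty}$ are unbounded in $n$.
\item[(b)] Fix $p$, distinct reals $a_{i}$ and non-zero reals $c_{i}$. The self-similar measure of the maps $x \mapsto tc_{i}x + a_{i}$, $0 < t < 1/\max |c_{i}|$, is absolutely continuous whenever $\prod (t|c_{i}|)^{p_{i}} > \prod p_{i}^{p_{i}}$.
\end{itemize}
\end{cor}

\begin{rem} If $h < \chi(t)$, then $\dim \mu_{t} < 1$, so $\mu_{t}$ is singular. Non-degeneracy cannot be dropped, since the family could be constant; it holds as soon as $x_{t}$ is injective for one $t \in J$. The interval $[0,1]$ can be replaced by any compact interval. In particular, the theorem covers Furstenberg measures of non-degenerate analytic families of invertible $2 \times 2$ matrices with positive entries: such matrices act as analytic contractions on the logarithm of the slope. The proof does not exhibit any particular good parameter. \end{rem}

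\begin{notation} I write $\dim$ for Hausdorff dimension, $T$ for the shift on $\Lambda^{\N}$, and $\omega|_{n}$ for the first $n$ letters of $\omega$. For a word $w$ of length $|w|$, $[w]$ is its cylinder and $f_{w} = f_{w_{1},t} \circ \cdots \circ f_{w_{|w|},t}$. Primes are derivatives in $x$, and $\|\cdot\|$ is the sup-norm on $[0,1]$. The derivative in the parameter has its own name:
\begin{displaymath} y_{t}(\omega) := \partial_{t}x_{t}(\omega). \end{displaymath}
Shannon entropy and mutual information are denoted by $H$ and $I$, and $[Z]_{r}$ is the cell of the $r$-grid containing the random variable $Z$. ``Is a function of'' always means almost surely. Finally, $a \lesssim b$ means $a \leq Cb$, where $C$ may depend on the family and other fixed data, but not on words or scales; $a \sim b$ means $a \lesssim b \lesssim a$.
\end{notation}

\section{Acknowledgements}

One step of the proof resembles an argument in Orponen's paper \cite{Or} on visibility. There, a projection is paired with a second object on the target space. The pairing is estimated, by Parseval and Cauchy--Schwarz, against an \emph{arbitrary} measure $\sigma$ on the directions satisfying a growth condition, and the freedom in $\sigma$ is then traded for an $L^{q}$ bound with some $q > 1$. For $t$ near $t_{0}$, the measures $\mu_{t}$ are essentially the projections $x + (t - t_{0})y$ of the planar law of $(x_{t_{0}},y_{t_{0}})$, so a similar pairing makes sense here. Proposition \ref{pairing} is the estimate against $\sigma$. The energy estimates used in \cite{Or} need a large growth exponent, whereas I use a Fourier estimate for the vertical slices of the planar measure, which allows any positive exponent.

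The idea that full dimension and a little Fourier decay should give absolute continuity is Shmerkin's \cite{Sh}. Lemma \ref{martingale} uses Hochman's \cite{Ho} idea of applying the Berry--Esseen theorem at every scale, and its conclusion is of the type proved by Khalil \cite{Kh}. The use of such a bound against a fractal set of frequencies is a form of the fractal uncertainty principle, compare \cite{DJ}. For linear projections along a non-degenerate curve and almost every parameter, related results on dimension and positive measure are in \cite{GGW,JO}; they are not used below.

\section{Proof of the main theorem}

After some preliminaries, I show that almost all parameters are ``regular'', study the vertical slices near a regular parameter, and deduce the bound $\dim E = 0$. Corollary \ref{cor} and sharpness are treated last.

\subsection{Preliminaries} The claim $\dim E = 0$ is local, so we restrict $t$ to a compact interval $J_{0} \subset J$. Then $0 < \kappa_{-} \leq |f_{i,t}'| \leq \kappa_{+} < 1$, and the chain rule gives the usual distortion estimates
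\begin{equation}\label{dist1} |f_{w}'(x)| \sim \|f_{w}'\|, \qquad |f_{w}''(x)| \lesssim \|f_{w}'\|, \qquad \big|\partial_{t}\log |f_{w}'(x)|\big| \lesssim |w|. \end{equation}
The maps extend holomorphically to contractions of a complex neighbourhood of $[0,1]$, for $t$ in a complex neighbourhood of $J_{0}$, and \eqref{dist1} persists there. So $x_{t}(\omega)$ is holomorphic in $t$ and continuous in $\omega$. Cauchy's estimates on discs of radii $\sim 1$ and $\sim 1/(1 + |w|)$ give
\begin{equation}\label{dist2} |\partial_{t}^{j}x_{t}(\omega)| \lesssim_{j} 1, \qquad |\partial_{t}^{j}x_{t}(\omega) - \partial_{t}^{j}x_{t}(\omega')| \lesssim_{j} (1 + |w|)^{j}\|f_{w}'\| \end{equation}
for $\omega,\omega' \in [w]$. By non-degeneracy and compactness, there is $k_{0} \geq 1$ such that
\begin{equation}\label{trans} \max_{0 \leq j \leq k_{0}} |\partial_{t}^{j}x_{t}(\omega) - \partial_{t}^{j}x_{t}(\omega')| \gtrsim 1, \qquad \omega_{1} \neq \omega_{1}', \ t \in J_{0}. \end{equation}
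For $0 < r \leq 1$, let $\calW_{t}(r)$ be the set of words $w$ such that $\|f_{w}'\| \leq r$, and no proper prefix of $w$ has this property. Their cylinders partition $\Lambda^{\N}$, and they satisfy $\|f_{w}'\| \sim r$ and $|w| \lesssim \log(2/r)$.

I use two known theorems.
\begin{thm}[Feng and Hu {\cite[Theorem 2.8]{FH}}]\label{FH} The measure $\mu_{t}$ is exact dimensional, and $\dim \mu_{t} = I(x_{t};\omega_{1})/\chi(t)$, where $I(x_{t};\omega_{1}) = h - H(\omega_{1} \mid x_{t})$.
\end{thm}
\begin{thm}[Rapaport \cite{Ra}]\label{Ra} Fix $t$. Assume that the maps $f_{i,t}$ have no common fixed point, and that for some $c > 0$ and infinitely many $n$, we have $\|f_{u} - f_{v}\| \geq c^{n}$ for all distinct $u,v \in \Lambda^{n}$. Then $\dim \mu_{t} = \min\{1,h/\chi(t)\}$.
\end{thm}

\subsection{Regular parameters} Call $t$ \emph{regular}, if $\dim \mu_{t} = 1$ and $y_{t}$ is not a function of $x_{t}$.
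\begin{prop}\label{regular} The non-regular parameters with $h > \chi(t)$ form a set of dimension zero.
\end{prop}
We need a lemma, which says that slices are either trivial or have positive dimension.
\begin{lemma}\label{slices} Fix $t$ and $k \geq 1$. Assume that $\partial_{t}^{i}x_{t}$ is a function of $x := x_{t}$ for $i < k$, but $z := \partial_{t}^{k}x_{t}$ is not. Then there are $\beta \in (0,1)$ and events $\Omega_{r}$, with $\PP(\Omega_{r}) \to 1$ as $r \to 0$, such that
\begin{displaymath} \PP(\Omega_{r} \cap \{z \in Y\} \mid x) \leq r^{\beta} \end{displaymath}
for all small $r$ and all intervals $Y$ of length $r$.
\end{lemma}
\begin{proof} Let $\calF_{j}$ be the $\sigma$-algebra generated by $\omega|_{j}$ and $x$, or equivalently by $\omega|_{j}$ and $x \circ T^{j}$. Since $T^{j}\omega$ is independent of $\omega|_{j}$, its law given $\calF_{j}$ is its law given $x \circ T^{j}$. Differentiating $x = f_{\omega|_{j}}(x \circ T^{j})$ a total of $k$ times in $t$, we find
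\begin{displaymath} z = A_{j} + B_{j} \cdot (z \circ T^{j}), \qquad B_{j} := f_{\omega|_{j}}'(x \circ T^{j}). \end{displaymath}
Here $A_{j}$ depends on $\omega|_{j}$ and the lower derivatives at $T^{j}\omega$, so $A_{j}$ and $B_{j}$ are $\calF_{j}$-measurable. Also $\kappa_{-} \leq |B_{j + 1}/B_{j}| \leq \kappa_{+}$.

By hypothesis, there are $a \in (0,1)$ and a set $S$ with $\mu_{t}(S) > 0$ such that, for $x \in S$, the conditional law of $z$ gives mass at most $1 - a$ to every interval of length $a$. Let $M := \sup |z|$, and fix $m$ with $4M\kappa_{+}^{m} \leq a/2$. Let $n \sim \log(1/r)$ be the largest integer with $r \leq a\kappa_{-}^{mn}/2$. The event $\{z \in Y\}$ is contained in each of the events
\begin{displaymath} C_{j} := \{\dist(A_{jm},Y) \leq M|B_{jm}|\} \in \calF_{jm}. \end{displaymath}
On $C_{j + 1}$ we have $\dist(z,Y) \leq 2M\kappa_{+}^{m}|B_{jm}|$. For $j < n$, this confines $z \circ T^{jm}$ to an $\calF_{jm}$-measurable interval of length $a$. Hence $\PP(C_{j + 1} \mid \calF_{jm}) \leq 1 - a$ whenever $x \circ T^{jm} \in S$, and consequently
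\begin{displaymath} \EE\big[\one_{C_{1} \cap \cdots \cap C_{n}}(1 - a)^{-N} \mid x\big] \leq 1, \qquad N := \#\{0 \leq j < n : x \circ T^{jm} \in S\}. \end{displaymath}
Take $\Omega_{r} := \{N \geq \mu_{t}(S)n/2\}$. Then $\PP(\Omega_{r}) \to 1$ by the ergodic theorem, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}] We first recall the standard argument from \cite{Ho} showing that Theorem \ref{Ra} applies outside a set of dimension zero. A common fixed point occurs for finitely many $t \in J_{0}$. Suppose that the separation hypothesis fails at $t$, and fix $c < \kappa_{-}$. For every large $n$, there are distinct $u,v \in \Lambda^{n}$ with $\|f_{u} - f_{v}\| < c^{n}$. Append a fixed infinite tail to $u$ and $v$, and cancel their common prefix. This gives
\begin{displaymath} |x_{t}(\omega) - x_{t}(\omega')| \leq (c/\kappa_{-})^{n} \end{displaymath}
for one of at most $|\Lambda|^{2n}$ pairs with $\omega_{1} \neq \omega_{1}'$. By \eqref{dist2} and \eqref{trans}, each such inequality confines $t$ to $O(1)$ intervals of length $O((c/\kappa_{-})^{n/k_{0}})$. Letting $n \to \infty$, and then $c \to 0$, shows that these parameters have dimension zero.

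Now assume $h > \chi(t)$. By Theorem \ref{FH}, $\omega_{1}$ is not a function of $x_{t}$. By \eqref{trans}, there is therefore a least $k(t) \in \{1,\ldots,k_{0}\}$ such that $\partial_{t}^{k(t)}x_{t}$ is not a function of $x_{t}$. It remains to show that $\{t : k(t) = k\}$ is countable for each $k \geq 2$.

Fix $t$ in this set. Conditioning further on $\one_{\Omega_{r}}$, Lemma \ref{slices} gives an integer $N$ with
\begin{equation}\label{ent1} H([\partial_{t}^{k}x_{t}]_{r} \mid x_{t}) \geq \tfrac{1}{N}\log \tfrac{1}{r} \end{equation}
for all small $r$. I claim that also, for all small $r$,
\begin{equation}\label{ent2} H([\partial_{t}^{k - 1}x_{t}]_{r} \mid [x_{t}]_{r}) \leq \tfrac{1}{4N}\log \tfrac{1}{r}. \end{equation}
Indeed, $V := (x_{t},\partial_{t}^{k - 1}x_{t})$ is a function of $x_{t}$. Let $n := \lceil (1 + \epsilon)\log(1/r)/\chi(t) \rceil$. By \eqref{dist2} and the ergodic theorem, the image of $[\omega|_{n}]$ under $V$ has diameter at most $r$ with probability tending to one. Thus $H([V]_{r} \mid \omega|_{n}) = o(\log(1/r))$. Moreover $H(\omega_{j + 1} \mid x_{t},\omega|_{j}) = H(\omega_{1} \mid x_{t})$, so by the chain rule and Theorem \ref{FH},
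\begin{displaymath} H([V]_{r}) \leq I(x_{t};\omega|_{n}) + o(\log \tfrac{1}{r}) = n\chi(t)\dim \mu_{t} + o(\log \tfrac{1}{r}). \end{displaymath}
Since $H([x_{t}]_{r}) = (\dim \mu_{t} + o(1))\log(1/r)$ and $\epsilon$ is arbitrary, \eqref{ent2} follows.

Split $\{t : k(t) = k\}$ into countably many classes, in each of which \eqref{ent1} and \eqref{ent2} hold with a common $N$ and for $r$ below a common threshold. Let $t,t'$ be in the same class, with $\Delta := |t - t'| > 0$ small. By Taylor's formula,
\begin{align*} x_{t'} & = x_{t} + (t' - t)y_{t} + O(\Delta^{2}),\\ \partial_{t}^{k - 1}x_{t'} & = \partial_{t}^{k - 1}x_{t} + (t' - t)\partial_{t}^{k}x_{t} + O(\Delta^{2}). \end{align*}
Both $y_{t}$ and $\partial_{t}^{k - 1}x_{t}$ are functions of $x_{t}$. So $x_{t}$ determines $[x_{t'}]_{\Delta^{2}}$ up to $O(1)$ choices, and
\begin{align*} \tfrac{1}{2N}\log \tfrac{1}{\Delta} & \geq H([\partial_{t}^{k - 1}x_{t'}]_{\Delta^{2}} \mid [x_{t'}]_{\Delta^{2}}) \geq H([\partial_{t}^{k - 1}x_{t'}]_{\Delta^{2}} \mid x_{t}) - O(1)\\ & \geq H([\partial_{t}^{k}x_{t}]_{\Delta} \mid x_{t}) - O(1) \geq \tfrac{1}{N}\log \tfrac{1}{\Delta} - O(1). \end{align*}
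Hence $\Delta$ is bounded from below, and each class is finite.
\end{proof}

\subsection{Fourier transforms of vertical slices} We will repeatedly use the following fact: if the events $C_{j} \in \calF_{j + 1}$ satisfy $\PP(C_{j} \mid \calF_{j}) \leq \theta_{j}$, then any prescribed collection of them occurs with probability at most the product of the corresponding $\theta_{j}$.

\begin{lemma}\label{martingale} Let $0 < \tau < 1/10$ and $A \geq 1$. Let $L$ be an integer, large in terms of $\tau$ and $A$, and put $\ell := L^{2}$. Let $Y$ be a random variable, and let $\calF_{0} \subset \cdots \subset \calF_{n}$ be finite $\sigma$-algebras with
\begin{displaymath} |Y - \EE[Y \mid \calF_{j}]| \leq AL^{-j}, \qquad 0 \leq j \leq n. \end{displaymath}
Call $j < n$ \emph{poor}, if $\Var(Y \mid \calF_{j}) < L^{-2j - 2\tau}$. If $\calG$ is an event on which at most $\tau n$ indices are poor, then
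\begin{displaymath} \int_{-L^{n}}^{L^{n}} \big|\EE[\one_{\calG}e^{-2\pi i\zeta Y}]\big|^{2\ell} \, d\zeta \lesssim L^{1 + 6\tau n}. \end{displaymath}
\end{lemma}
\begin{proof} Take $2\ell$ independent copies of the whole system, and let $S := Y_{1} - Y_{2} + \cdots - Y_{2\ell}$. Let $\calG^{\ast}$ be the event that $\calG$ occurs in every copy. The integrand is the Fourier transform of the law of $S$ restricted to $\calG^{\ast}$. Testing against a positive definite bump function, we see that it suffices to prove
\begin{equation}\label{smallball} \PP(\calG^{\ast} \cap \{|S| \leq L^{-n}\}) \leq L^{1 - (1 - 6\tau)n}. \end{equation}
Write $\calF_{j}$ also for the product $\sigma$-algebra, and set $M_{j} := \EE[S \mid \calF_{j}]$ and $D_{j} := M_{j + 1} - M_{j}$. Given $\calF_{j}$, the increment $D_{j}$ is a sum of $2\ell$ independent centred variables bounded by $AL^{-j}$. By Hoeffding's inequality, the event $U_{j} := \{|D_{j}| \geq L^{1 + \tau - j}\}$ satisfies
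\begin{displaymath} \PP(U_{j} \mid \calF_{j}) \leq 2\exp(-L^{2\tau}/(4A^{2})) \leq L^{-2}. \end{displaymath}
Call $j$ \emph{rich}, if it is poor for at most $\ell$ copies. For rich $j$,
\begin{displaymath} \Var(D_{j} \mid \calF_{j}) \geq \ell(L^{-2j - 2\tau} - A^{2}L^{-2j - 2}) \geq \tfrac{1}{2}L^{2 - 2j - 2\tau}. \end{displaymath}
So, by the Berry--Esseen theorem, the event $C_{j} := \{j \text{ is rich and } |M_{j + 1}| \leq 2L^{\tau - j}\}$ satisfies
\begin{displaymath} \PP(C_{j} \mid \calF_{j}) \leq O(L^{-1 + 2\tau}) \leq L^{-1 + 3\tau}. \end{displaymath}

Assume that the event in \eqref{smallball} occurs. Then at least $(1 - 2\tau)n - 1$ of the indices $j \leq n - 2$ are rich. For these,
\begin{displaymath} |M_{j + 2}| \leq |S| + 2\ell AL^{-j - 2} \leq 3AL^{-j} \leq L^{\tau - j}, \end{displaymath}
so $C_{j}$ or $U_{j + 1}$ occurs. Let $I_{2}$ be the set of $j < n$ for which $U_{j}$ occurs, and let $I_{1}$ be the set of the other $j < n$ for which $C_{j}$ occurs. We have shown that $|I_{1}| + 2|I_{2}| \geq (1 - 2\tau)n - 1$. A prescribed pair $(I_{1},I_{2})$ of this kind has probability at most
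\begin{displaymath} L^{-(1 - 3\tau)|I_{1}| - 2|I_{2}|} \leq L^{1 - (1 - 5\tau)n}. \end{displaymath}
There are at most $3^{n} \leq L^{\tau n}$ pairs, and \eqref{smallball} follows.
\end{proof}

If $X$ is an interval with $\mu_{t}(X) > 0$, write $\PP_{X} := \PP(\,\cdot \mid x_{t} \in X)$. Let $\nu_{X}$ be the law of $y_{t}$ under $\PP_{X}$.

\begin{prop}\label{LD} Let $t_{\ast}$ be a regular parameter in the interior of $J_{0}$.
\begin{itemize}
\item[(a)] For every $\epsilon_{0} > 0$, there are $\eta,r_{0} > 0$ and a neighbourhood $U$ of $t_{\ast}$ such that the following holds for $t \in U$ and $r < r_{0}$. One can remove mass at most $r^{\eta}$ from $\mu_{t}$ so that the remaining measure gives mass at most $r^{1 - \epsilon_{0}}$ to every interval of length $r$.
\item[(b)] For every $\tau \in (0,1)$, there are $c,r_{0} > 0$ and a neighbourhood $U$ of $t_{\ast}$ such that the following holds for $t \in U$ and $r < r_{0}$. All the intervals $X$ of the $r$-grid, except for a family of total $\mu_{t}$-mass at most $r^{c}$, satisfy
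\begin{displaymath} \int |\widehat{\nu_{X}}| \, d\varsigma \leq r^{c} \end{displaymath}
for every probability measure $\varsigma$ on $[-r^{-2/3},r^{-2/3}]$ which gives mass at most $r^{\tau}$ to each unit interval.
\end{itemize}
\end{prop}
\begin{proof} Let $\beta$ and $\Omega_{r}$ come from Lemma \ref{slices}, applied at $t_{\ast}$ with $k = 1$. Fix $0 < \epsilon < \beta/20$, and then a large integer $R$. Put $\rho := R^{-1 + 2\epsilon}$, and let $U$ be the $R^{-1}$-neighbourhood of $t_{\ast}$. In this proof, $r$ is small in terms of $R$.

\emph{Step 1: typical blocks.} Let $\calV := \calW_{t_{\ast}}(R^{-1 + \epsilon})$. For $v \in \calV$, let $(x_{v},y_{v})$ be the value of $(x_{t_{\ast}},y_{t_{\ast}})$ at some point of $[v]$. By \eqref{dist2},
\begin{equation}\label{osc} |x_{t}(\omega) - x_{v}| + |y_{t}(\omega) - y_{v}| \leq \rho/2, \qquad \omega \in [v], \ t \in U. \end{equation}
Let $\Omega$ consist of those $\omega \in \Omega_{4\rho}$ for which $\mu_{t_{\ast}}(B(x_{t_{\ast}}(\omega),4\rho)) \leq \rho^{1 - \epsilon}$. Since $\mu_{t_{\ast}}$ has exact dimension one, $\PP(\Omega) \to 1$ as $R \to \infty$. Call $v \in \calV$ \emph{typical}, if $\PP(\Omega \mid [v]) \geq 1/2$. For large $R$ and all $a,b \in \R$, I claim that
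\begin{align} \PP\{v \text{ is not typical}\} & \leq 4^{-1/\epsilon}, \label{b0}\\
\PP\{v \text{ is typical},\ |x_{v} - a| \leq \rho\} & \leq R^{-1 + 3\epsilon}, \label{b1}\\
\PP\{v \text{ is typical},\ |x_{v} - a| \leq \rho,\ |y_{v} - b| \leq \rho\} & \leq R^{-1 - \beta/2}. \label{b2} \end{align}
The first bound is Markov's inequality. If the event in \eqref{b1} is non-empty, then $\mu_{t_{\ast}}(B(a,2\rho)) \leq \rho^{1 - \epsilon}$, which gives \eqref{b1}. In that case, Lemma \ref{slices} bounds the probability in \eqref{b2} by $2(4\rho)^{\beta}\rho^{1 - \epsilon} \leq R^{-1 - \beta/2}$.

\emph{Step 2: proof of (a).} Fix $t \in U$, and choose $n$ with $R^{-n - 1} < r \leq R^{-n}$. For $0 \leq j \leq n$, let $w^{j}$ be the prefix of $\omega$ in $\calW_{t}(R^{-j})$, and let $v^{j} \in \calV$ be the block which follows it. Given $w^{j}$, the block $v^{j}$ has its unconditional law. By \eqref{dist1}, we have $\|f_{w^{j}v^{j}}'\| \gtrsim R^{-j - 1 + \epsilon}$, so $w^{j}v^{j}$ is a prefix of $w^{j + 1}$. Let $\Omega'$ be the event that at most $\epsilon n$ of the blocks $v^{0},\ldots,v^{n - 1}$ are not typical. By \eqref{b0},
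\begin{equation}\label{ld1} 1 - \PP(\Omega') \leq 2^{n}4^{-n} = 2^{-n}. \end{equation}
Let $X$ be an interval of length $r$, and assume $x_{t}(\omega) \in X$. For $j < n$, the point $x_{t}(T^{|w^{j}|}\omega)$ lies in $f_{w^{j}}^{-1}(X)$, an interval of length $\lesssim R^{-1}$. By \eqref{osc}, it follows that $|x_{v^{j}} - a| \leq \rho$ for a point $a = a(w^{j},X)$. Summing over the possible sets of typical indices, \eqref{b1} gives
\begin{displaymath} \PP(\Omega' \cap \{x_{t} \in X\}) \leq 2^{n}R^{-(1 - 3\epsilon)(1 - \epsilon)n} \leq r^{1 - 5\epsilon}. \end{displaymath}
With $\epsilon \leq \epsilon_{0}/5$, this and \eqref{ld1} prove (a).

\emph{Step 3: few flat indices.} For (b), put
\begin{displaymath} \tau_{1} := \tau/12, \qquad m := \lceil 2/\tau_{1} \rceil, \qquad \gamma := \tau_{1}/(4m), \qquad \epsilon := \beta\gamma/40. \end{displaymath}
Fix a grid interval $X$. Let $b = b(w^{j},X)$ be the mean of $y_{t}(T^{|w^{j}|}\omega)$ under $\PP_{X}$, given $w^{j}$. Call $j < n$ \emph{flat}, if the corresponding conditional variance is at most $R^{-2}$. Call $j$ \emph{central}, if $|y_{v^{j}} - b| \leq \rho$.

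If $\Omega'$ occurs and at least $\gamma n$ indices are central, then at least $\gamma n/2$ indices are both typical and central. By \eqref{b1} and \eqref{b2}, the $\PP$-probability of this happening together with $x_{t} \in X$ is at most
\begin{displaymath} 4^{n}R^{-(1 - 4\epsilon)n}R^{-\beta\gamma n/4} \leq 4^{n}R^{-n}R^{-\beta\gamma n/8}. \end{displaymath}
The sum of these bounds over the $\lesssim R^{n + 1}$ intervals $X$ is at most $2^{-n}$.

Under $\PP_{X}$, and given $w^{j}$, a flat index fails to be central with probability at most $4R^{-2}\rho^{-2} \leq 4^{-1/\gamma}$, by \eqref{osc} and Chebyshev's inequality. So the $\PP_{X}$-probability of having at least $\gamma n$ flat, non-central indices is at most $2^{-n}$. Let $\calG$ be the event that fewer than $2\gamma n$ indices are flat. Together with \eqref{ld1}, we have shown that
\begin{displaymath} \sum_{X} \mu_{t}(X)(1 - \PP_{X}(\calG)) \leq 3 \cdot 2^{-n}. \end{displaymath}
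We discard those $X$ with $1 - \PP_{X}(\calG) > 2^{-n/2}$. Their total mass is at most $3 \cdot 2^{-n/2}$, which is at most a fixed positive power of $r$.

\emph{Step 4: proof of (b).} Fix a remaining $X$, and work under $\PP_{X}$. Put $L := R^{m}$ and $n_{1} := \lfloor 3n/(4m) \rfloor$, so that $L^{n_{1}}$ is comparable to $r^{-3/4}$, with constants depending on $L$. For $j \leq n_{1}$, let $\calF_{j}$ be generated by $w := w^{mj}$. Writing $\omega' := T^{|w|}\omega$, we have
\begin{displaymath} y_{t}(\omega) = (\partial_{t}f_{w})(x_{t}(\omega')) + f_{w}'(x_{t}(\omega'))y_{t}(\omega'). \end{displaymath}
The point $x_{t}(\omega')$ is confined to an interval of length $\lesssim r/\|f_{w}'\|$. By \eqref{dist1}, it follows that
\begin{displaymath} y_{t}(\omega) = A_{w} + B_{w}y_{t}(\omega') + O(r\log \tfrac{1}{r}), \end{displaymath}
where $A_{w},B_{w}$ depend only on $w$ and $X$, and $|B_{w}| \sim L^{-j}$. The error is much smaller than $R^{-2}L^{-j}$. Hence $Y := y_{t}$ satisfies the hypothesis of Lemma \ref{martingale}, with $A$ independent of $R$. If $mj$ is not flat, the conditional standard deviation of $Y$ is at least $R^{-2}L^{-j} \geq L^{-j - \tau_{1}}$. So, on $\calG$, at most $2\gamma n \leq \tau_{1}n_{1}$ indices are poor.

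Apply the lemma with $\tau_{1}$ and $n_{1}$. The function $\Psi(\zeta) := \EE_{X}[\one_{\calG}e^{-2\pi i\zeta Y}]$ satisfies
\begin{displaymath} \int_{|\zeta| \leq 2r^{-2/3}} |\Psi(\zeta)|^{2\ell} \, d\zeta \lesssim_{L} r^{-\tau/2}. \end{displaymath}
Let $c_{1} := \tau/(8\ell + 4)$. Since $|\Psi'| \lesssim 1$, each point with $|\Psi| > r^{c_{1}}$ has a neighbourhood of length at most one which contributes $\gtrsim_{L} r^{(2\ell + 1)c_{1}} = r^{\tau/4}$ to this integral. Thus the set of such points in $[-r^{-2/3},r^{-2/3}]$ is covered by $\lesssim_{L} r^{-3\tau/4}$ unit intervals. As $|\widehat{\nu_{X}} - \Psi| \leq 2^{-n/2}$, we conclude that
\begin{displaymath} \int |\widehat{\nu_{X}}| \, d\varsigma \lesssim_{L} r^{c_{1}} + r^{\tau/4} + 2^{-n/2}. \end{displaymath}
This proves (b).
\end{proof}

\subsection{Proof of the bound for $\dim E$} For $0 < \delta \leq 1$, a \emph{$\delta$-test function} is a real function $g \in C^{1}([0,1])$ with
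\begin{displaymath} |g| \leq 1, \qquad |g'| \leq \delta^{-1}, \qquad \Big|\int_{a}^{b} g\Big| \leq \delta \quad \text{for all } a,b \in [0,1]. \end{displaymath}
We measure the oscillation of $\mu_{t}$ at scale $\delta$ by
\begin{displaymath} W_{t}(\delta) := \sup\Big\{\int g \, d\mu_{t} : g \text{ is a $\delta$-test function}\Big\}. \end{displaymath}
This quantity is almost monotone:
\begin{equation}\label{mono} W_{t}(\delta) \lesssim W_{t}(\Delta), \qquad 0 < \delta \leq \Delta \leq 1. \end{equation}
To see this, write $\mu_{t}$ as a convex combination of the measures $f_{w\sharp}\mu_{t}$, $w \in \calW_{t}(\delta/\Delta)$. If $g$ is a $\delta$-test function, then $g \circ f_{w}$ is a bounded multiple of a $\Delta$-test function. The bound for its integrals follows from \eqref{dist1} by integration by parts.

\begin{prop}\label{pairing} Let $t_{\ast}$ be as in Proposition \ref{LD}, and let $\tau \in (0,1)$. There are $c > 0$ and a neighbourhood $U$ of $t_{\ast}$ such that the following holds for all large $K$, with $\delta := K^{-10}$. Let $\sigma$ be a finitely supported probability measure on an interval $I \subset U$ of length at most $K\delta$, and assume that $\sigma(B(t,\delta)) \leq K^{-\tau}$ for all $t$. Then
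\begin{displaymath} \int W_{t}(\delta) \, d\sigma(t) \leq K^{-c}. \end{displaymath}
\end{prop}
\begin{proof} Let $c_{0}$ be the constant from Proposition \ref{LD}(b), applied with $\tau/4$. We may assume $c_{0} \leq \tau/4$. Then apply Proposition \ref{LD}(a) with $\epsilon_{0} := c_{0}/20$, and let $U$ be an interval contained in both neighbourhoods. Fix $t_{0} \in I$, and abbreviate
\begin{displaymath} x := x_{t_{0}}, \qquad y := y_{t_{0}}, \qquad \mu := \mu_{t_{0}}, \qquad r := K^{-2}. \end{displaymath}
Words and slices are also taken at $t_{0}$. For each $t$ in the support of $\sigma$, choose a $\delta$-test function $g_{t}$ with $\int g_{t} \, d\mu_{t} \geq W_{t}(\delta)/2$. Define
\begin{displaymath} G(u,v) := \int g_{t}(u + (t - t_{0})v) \, d\sigma(t). \end{displaymath}
We only use $G$ for bounded $v$, and for $u$ within $O(r)$ of the attractor, so all the arguments of $g_{t}$ lie in $(0,1)$. The function $G$ is bounded by one, $\delta^{-1}$-Lipschitz in $u$, and $K$-Lipschitz in $v$. Since $x_{t} = x + (t - t_{0})y + O(K^{2}\delta^{2})$,
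\begin{equation}\label{p1} \int W_{t}(\delta) \, d\sigma(t) \lesssim \EE|G(x,y)| + K^{-8}. \end{equation}

We first replace $x$ by a uniformly distributed variable. Let $w \in \calW_{t_{0}}(r)$, and let $y_{w}$ be a value of $y$ on $[w]$. By \eqref{dist2}, replacing $y$ by $y_{w}$ on $[w]$, or the other way round, changes $G$ by $O(Kr\log K) = O(K^{-1/2})$. The function $|G(f_{w}(\cdot),y_{w})|$ oscillates by at most $r$ on intervals of length $\delta$. So Proposition \ref{LD}(a), at scale $\delta$, gives
\begin{displaymath} \int |G(f_{w}(u),y_{w})| \, d\mu(u) \lesssim \delta^{\eta} + \delta^{-\epsilon_{0}}\Big(r + \frac{1}{r}\int_{f_{w}([0,1])} |G(u,y_{w})| \, du\Big). \end{displaymath}
If $\omega \in [w]$ and $x(\omega)$ lies in the $r$-grid interval $X$, then $f_{w}([0,1])$ is contained in the concentric interval $3X$. Averaging over $\omega$, we get
\begin{equation}\label{p2} \EE|G(x,y)| \lesssim \delta^{\eta} + \delta^{-\epsilon_{0}}\Big(K^{-1/2} + \sum_{X} \frac{\mu(X)}{r}\int\!\!\int_{3X} |G(u,v)| \, du \, d\nu_{X}(v)\Big). \end{equation}

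The exceptional intervals of Proposition \ref{LD}(b) contribute $O(r^{c_{0}})$ to the sum. Fix any other $X$. Let $\varphi$ be a smooth cutoff which equals one on $5X$, is supported in $7X$, and satisfies $|\varphi'| \lesssim 1/r$. For $u \in 3X$, the functions $g_{t}$ in the definition of $G$ may be replaced by $\psi_{t} := \varphi g_{t}$. Extend the $u$-integration to $\R$, apply Parseval's formula, and use $2|ab| \leq |a|^{2} + |b|^{2}$. This yields
\begin{align} \int\!\!\int_{3X} |G|^{2} \, du \, d\nu_{X} & \leq \iiint \widehat{\psi_{t}}(\xi)\overline{\widehat{\psi_{t'}}(\xi)}\,\widehat{\nu_{X}}(\xi(t' - t)) \, d\sigma(t') \, d\sigma(t) \, d\xi \notag\\
& \leq \iint |\widehat{\psi_{t}}(\xi)|^{2}\Big(\int |\widehat{\nu_{X}}(\xi(t' - t))| \, d\sigma(t')\Big) \, d\xi \, d\sigma(t). \label{p3} \end{align}
We have $\|\psi_{t}\|_{2}^{2} \lesssim r$ and $\|\psi_{t}'\|_{2}^{2} \lesssim r\delta^{-2}$. Also $\psi_{t} = (\varphi\Gamma)' - \varphi'\Gamma$, where $\Gamma$ is a primitive of $g_{t}$ with $|\Gamma| \leq \delta$. Consequently, the frequencies outside the range
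\begin{displaymath} K^{-\tau/4} \leq \delta|\xi| \leq K^{\tau/4} \end{displaymath}
contribute $\lesssim r(K^{-\tau/2} + \delta^{2}r^{-2}) \lesssim r^{1 + c_{0}}$ to \eqref{p3}. For $\xi$ in this range, let $\varsigma$ be the image of $\sigma$ under $t' \mapsto \xi(t' - t)$. It is supported in $\{|\zeta| \leq K^{1 + \tau/4}\} \subset \{|\zeta| \leq r^{-2/3}\}$. By the growth condition on $\sigma$, it gives each unit interval mass $O(K^{-3\tau/4}) \leq r^{\tau/4}$. So the inner integral in \eqref{p3} is at most $r^{c_{0}}$, and \eqref{p3} is $\lesssim r^{1 + c_{0}}$ altogether.

By Cauchy--Schwarz, the sum in \eqref{p2} is $\lesssim r^{c_{0}/2} = K^{-c_{0}}$. Since $\delta^{-\epsilon_{0}} = K^{c_{0}/2}$, the proposition follows from \eqref{p1} and \eqref{p2}.
\end{proof}

We now use the freedom in the choice of $\sigma$. Keep $t_{\ast},\tau,U,c$ as in Proposition \ref{pairing}. If $I \subset U$ has length at most $\delta^{9/10} = K\delta$, then
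\begin{equation}\label{count} \{t \in I : W_{t}(\delta) > \delta^{c/10}\} \text{ is covered by } O(\delta^{-\tau/10}) \text{ intervals of length } \delta. \end{equation}
Otherwise, the set would contain at least $K^{\tau}$ points which are $3\delta$-separated, and the uniform measure on them would contradict the proposition.

Choose $N$ with $(9/10)^{N} \leq \tau$, and put
\begin{displaymath} c' := (9/10)^{N}c/20, \qquad \delta_{i} := \delta^{(9/10)^{i}}, \qquad E_{\delta} := \{t \in U : W_{t}(\delta) > \delta^{c'}\}. \end{displaymath}
If $\delta$ is small and $t \in E_{\delta}$, then \eqref{mono} gives $W_{t}(\delta_{i}) > \delta_{i}^{c/10}$ for $0 \leq i < N$. By \eqref{count}, the part of $E_{\delta}$ in any interval of length $\delta_{i + 1}$ is covered by $O((\delta_{i + 1}/\delta_{i})^{\tau})$ intervals of length $\delta_{i}$. Hence $E_{\delta}$ is covered by $\lesssim \delta_{N}^{-1}\delta^{-\tau} \leq \delta^{-2\tau}$ intervals of length $\delta$. It follows that
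\begin{displaymath} \dim \Big(\limsup_{n \to \infty} E_{2^{-n}}\Big) \leq 2\tau. \end{displaymath}

Let $t \in U$ lie outside this set. Let $\phi_{\delta}$ be a smooth, even, compactly supported approximate identity, and write $F_{\delta} := \mu_{t} \ast (\phi_{\delta} - \phi_{2\delta})$. The function $(\operatorname{sgn} F_{\delta}) \ast (\phi_{\delta} - \phi_{2\delta})$ is a bounded multiple of a $\delta$-test function. So, for all small dyadic $\delta$,
\begin{displaymath} \|F_{\delta}\|_{L^{1}} \lesssim W_{t}(\delta) \leq \delta^{c'}. \end{displaymath}
Trivially $\|F_{\delta}\|_{L^{\infty}} \lesssim \delta^{-1}$, and thus $\|F_{\delta}\|_{L^{q}}^{q} \lesssim \delta^{c' - (q - 1)}$. If $1 < q < 1 + c'$, the functions $\mu_{t} \ast \phi_{2^{-n}}$ therefore converge in $L^{q}$, and the limit is the density of $\mu_{t}$.

The regular parameters in the interior of $J_{0}$ are covered by countably many of the neighbourhoods $U$. So the regular parameters for which $\mu_{t}$ has no density in any $L^{q}$, $q > 1$, have dimension at most $2\tau$. Let $\tau \to 0$, and recall Proposition \ref{regular}. This proves the bound $\dim E = 0$.

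\subsection{Proof of Corollary \ref{cor}} For (a), apply Theorem \ref{main} to all the iterated families $\{f_{w} : w \in \Lambda^{n}\}$, with all positive rational probability vectors. These families are non-degenerate, and the union of the countably many exceptional sets has dimension zero. Fix $t$ outside the union. By \eqref{dist1}, a vector $(p_{w})_{w \in \Lambda^{n}}$ satisfies
\begin{displaymath} h - \chi(t) \geq \sum_{w} p_{w}\log \frac{\|f_{w}'\|}{p_{w}} - C, \end{displaymath}
with $C$ independent of $n$. If $p_{w}$ is proportional to $\|f_{w}'\|$, the right hand side equals $\log \sum_{w} \|f_{w}'\| - C$. This is positive for a suitable $n$, and stays positive for a nearby rational vector. So the attractor supports an absolutely continuous probability measure.

For (b), note that $x_{t}(\omega) = \sum_{j \geq 1} a_{\omega_{j}}c_{\omega_{1}} \cdots c_{\omega_{j - 1}}t^{j - 1}$, and that the coefficients of this power series determine $\omega$. So the family is non-degenerate. Locally in $t$, the maps send a fixed large interval into its interior, and Theorem \ref{main} applies.

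\subsection{Sharpness of the bound} It remains to see that $E$ can be residual. The phenomenon was found by Nazarov, Peres and Shmerkin \cite{NPS}; here is a simple instance. For $t \in (1,2)$, consider the four maps
\begin{displaymath} x \mapsto \frac{x + a + tb}{3}, \qquad a,b \in \{0,1\}, \end{displaymath}
on $[-1,3]$, with equal weights. Then $h = \log 4 > \log 3 = \chi(t)$. We have $x_{t} = \sum a_{j}3^{-j} + t\sum b_{j}3^{-j}$, and the two sums determine $\omega$, so the family is non-degenerate. Moreover,
\begin{displaymath} |\widehat{\mu_{t}}(\xi)| = \prod_{j \geq 1} |\cos(\pi 3^{-j}\xi)\cos(\pi 3^{-j}t\xi)|. \end{displaymath}
If $t = u/v$ with $u,v \in \N$, then $|\widehat{\mu_{t}}(3^{n}v)|$ is non-zero and independent of $n \geq 0$. So $\mu_{t}$ is not absolutely continuous, and by the Jessen--Wintner law of pure types it is singular.

For each $k$, the existence of an open set with length less than $1/k$ and $\mu_{t}$-measure greater than $1 - 1/k$ is an open condition on $t$. Hence the singular parameters form a $G_{\delta}$ set. This set contains the rationals in $(1,2)$, so it is residual. The proof of Theorem \ref{main} is complete.

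\end{document}
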